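\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{algorithm,algpseudocode}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ball}{\mathtt{ball}}
\newcommand{\Top}{\mathtt{top}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The FPT Approximation Threshold of Capacitated $k$-Clustering under Symmetric Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

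\begin{abstract}
We study $k$-clustering with hard, non-uniform capacities in general metrics, where the objective is a monotone symmetric norm $f$ of the connection distances. Dai, Li and Peng gave a $(3+\epsilon)$-approximation for every such norm in FPT time, parameterized by $k$ and $\epsilon$.

We replace $3$ by an explicit quantity $\alpha(f)\le 3$: the largest factor by which $f$ can grow when a $1/e$ fraction of every coordinate is tripled. Our algorithm is deterministic and runs in time $2^{\poly(k/\epsilon)}$ times a fixed polynomial. It improves the FPT ratio for capacitated $k$-median from $3+\epsilon$ to $1+\frac2e+\epsilon$, and for capacitated $k$-means from $9+\epsilon$ to $1+\frac8e+\epsilon$. Under Gap-ETH, our ratio is optimal for every family of norms that is invariant under replicating coordinates. This includes the $L_p$ and top-$cn$ norms.

The proof uses Hall's theorem to reduce the capacity constraints to a large collection of coverage conditions. A cutting-plane procedure with few guesses then meets all of these conditions at once, up to a factor of $1-\frac1e$.
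\end{abstract}

\section{Introduction}

An instance of capacitated $k$-clustering consists of a set $F$ of facilities with capacities $(u_i)_{i\in F}$, a set $C$ of $n$ clients, a metric $d$ on $F\cup C$, and an integer $k$. A solution opens at most $k$ facilities and assigns each client to one of them, with at most $u_i$ clients going to facility $i$. In the \emph{minimum-norm} problem \cite{CS19}, the cost is a monotone symmetric norm $f$ of the vector of connection distances. The norms $L_\infty$ and $L_1$ give capacitated $k$-center and $k$-median, and the square of $L_2$ gives capacitated $k$-means. We write $N=|F|+|C|$.

In polynomial time, the best known ratios are $9$ for capacitated $k$-center \cite{An15} and $O(\log k)$ for capacitated $k$-median \cite{ABM19}. Much more is possible in \emph{FPT time}, that is, in time $g(k,\epsilon)\cdot\poly(N)$. Without capacities, Cohen-Addad, Gupta, Kumar, Lee and Li \cite{CGKLL19} obtained the ratios $1+\frac2e+\epsilon$ for $k$-median and $1+\frac8e+\epsilon$ for $k$-means, and proved them optimal under Gap-ETH. With capacities, Adamczyk, Byrka, Marcinkowski, Meesum and W{\l}odarczyk \cite{ABM19} obtained $7+\epsilon$ for $k$-median. Cohen-Addad and Li \cite{CL19} improved this to $3+\epsilon$, and obtained $9+\epsilon$ for $k$-means.

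Dai, Li and Peng \cite{DLP26} extended the ratio $3+\epsilon$ to every monotone symmetric norm. For the top-$cn$ norm, which sums the $cn$ largest distances, they also obtained $\min\{3,1+\frac2{ec}\}+\epsilon$, but only without capacities. The constant $3$ cannot be improved for all norms at once, because it is optimal for $L_\infty$ \cite{GJ23}. That lower bound does not apply to a norm such as $L_1$. To our knowledge, the gaps between $1+\frac2e$ and $3$ for capacitated $k$-median, and between $1+\frac8e$ and $9$ for capacitated $k$-means, have been open since 2019; see \cite{CMD26} for a recent account.

\subsection{Our Results}

Let $v\in\R^n_{\ge0}$ and $q\in[0,1]$. For each $j$, take an interval of length $1-q$ with value $v_j$ and an interval of length $q$ with value $3v_j$. Lay these $2n$ intervals along $[0,n]$ in non-increasing order of value. Let $T_q(v)\in\R^n_{\ge0}$ be the vector whose $\ell$-th coordinate is the average value on $[\ell-1,\ell]$. We write $T=T_{1/e}$ and define
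\[
\alpha(f):=\sup_{v\ne0}\frac{f(T(v))}{f(v)}\ \le\ 3 .
\]

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ and every monotone symmetric norm $f$ given by a value oracle, minimum-norm capacitated $k$-clustering has a deterministic $(\alpha(f)+\epsilon)$-approximation algorithm with running time $2^{\poly(k/\epsilon)}\cdot\poly(N)$. The degrees of the polynomials are absolute constants.
\end{theorem}

Evaluating $\alpha(f)$ (Lemma~\ref{lem:values}) gives the following.

\begin{corollary}\label{cor:main}
With hard non-uniform capacities, the following ratios are achievable up to an additive $\epsilon$, in the time of Theorem~\ref{thm:main}.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lcc}
\hline
objective & previous FPT ratio & new ratio\\ \hline
$k$-median & $3$ \cite{CL19} & $1+2/e\approx1.736$\\
$k$-means & $9$ \cite{CL19} & $1+8/e\approx3.943$\\
$L_p$, $1\le p<\infty$ & $3$ \cite{DLP26} & $\big(1+(3^p-1)/e\big)^{1/p}$\\
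top-$cn$ & $3$ \cite{DLP26} & $\min\{3,\,1+2/(ec)\}$\\
ordered norm & $3$ \cite{DLP26} & $1+2\max_{m\in[n]}\omega(m/e)/\omega(m)$\\ \hline
\end{tabular}
\end{center}
In the last row, $\omega(s)=\int_0^s w_{\lceil z\rceil}\,dz$, where $w_1\ge\dots\ge w_n\ge0$ are the weights of the norm.
\end{corollary}

Theorem~\ref{thm:main} follows from a statement that mentions no norm. We write $x\preceq y$ if, for every $\ell\in[n]$, the sum of the $\ell$ largest coordinates of $x$ is at most that of $y$.

\begin{theorem}\label{thm:list}
In deterministic time $2^{\poly(k/\epsilon)}\cdot\poly(N)$ one can compute a list of feasible solutions with the following property. For every feasible solution, with distance vector $v$, some solution in the list has a distance vector $y\preceq(1+\epsilon)\,T(v)$.
\end{theorem}

Hence several norms can be handled together. If some solution meets budgets $L_1,\dots,L_r$ for norms $f_1,\dots,f_r$, we find one that meets the budgets $(\alpha(f_h)+\epsilon)L_h$. For example, we get a $(3+\epsilon,1+\frac2e+\epsilon)$-approximation for the ($k$-center, $k$-median) problem with capacities. Without capacities, $(3,1+\frac2e+\epsilon)$ was shown in \cite{DLP26}.

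Our last result shows that $\alpha$ is the right quantity. Let $x^{(m)}$ be the vector obtained by repeating each coordinate of $x$ exactly $m$ times. A family $(f_n)_{n\ge1}$ of monotone symmetric norms, with $f_n$ defined on $\R^n_{\ge0}$, is \emph{replication-invariant} if $f_{mn}(x^{(m)})=f_n(x)$ for all $m,n,x$. After normalization, the $L_p$ and top-$cn$ norms are of this kind, and so are their sums and maxima.

\begin{theorem}\label{thm:hard}
Let $(f_n)$ be replication-invariant and let $\alpha'<\sup_n\alpha(f_n)$ be a constant. Under (randomized) Gap-ETH, capacitated $k$-clustering with objective $(f_n)$ has no $\alpha'$-approximation in time $g(k)\cdot\poly(N)$, even if all capacities are equal.
\end{theorem}

The improvement is in the ratio and in determinism, and not in speed. For top-$\ell$ norms, for instance, the randomized algorithms of \cite{DLP26} have the smaller factor $(k/\epsilon)^{O(k)}$ in their running time.

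\subsection{Our Techniques}

\paragraph{From capacities to coverage.}
Fix a target solution. Group its clients into \emph{slots} by their cluster and their rounded distance $\rho$. For each slot we create as many seats as it has clients. About a $1-\frac1e$ fraction of the seats are \emph{direct}, and must be filled by clients within distance $\rho$ of the facility that we open for the cluster. The rest are \emph{backup} seats, for which distance about $3\rho$ is allowed. A perfect matching between clients and seats reproduces the cluster sizes exactly and has the cost profile $T(v)$.

Suppose we know a point, called a \emph{pivot}, within distance $\rho$ of the target facility. As in \cite{CGKLL19,CL19,DLP26}, we keep only the candidate facilities near the pivot. Then there is a known set $E$ that contains the slot and lies within $3\rho$ of every candidate. Hall's condition now reduces to the following requirement: outside any union of such sets $E$, any collection of direct seats covers a $1-\frac1e$ fraction of what the target solution covers there. An error proportional to the number of these seats is harmless.

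\paragraph{Meeting all coverage conditions at once.}
The number of conditions is exponential in $k$. For multi-objective submodular maximization as in \cite{CVZ10}, the exponent of $N$ would grow with this number. We instead keep a fractional model of the target solution and choose the facilities one at a time. Each must cover at least as well as the model does, in all conditions. If the target facility would fail this test, we guess a condition that it fails, and obtain a cut that improves the model. A quadratic potential bounds the number of cuts. If it would pass, we take the passing facility of largest capacity, so no capacity ever has to be guessed. The potential argument is in the style of weak regularity \cite{FK99,TTV09}, and the loop is in the style of round-or-cut \cite{CFLP00}. The largest-capacity rule is also used in \cite{CL19,DLP26}.

\paragraph{Slots without a pivot.}
A small slot hidden among many other clients may have no pivot that we can find. For norms close to $L_\infty$, such a slot cannot be ignored. The algorithm of \cite{DLP26} opens a nearby large facility in this case, which gives up the direct seats. We show that such a slot has many more clients within distance $3\rho$ than it needs. Few guesses suffice to make every candidate keep enough of this surplus for Hall's condition.

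\subsection{Other Related Work}

The bound $T(v)$ is a form of the mixture of occurrence-time vectors that \cite{DLP26} uses, in expectation, for the uncapacitated top-$cn$ problem. The matching lower bound for that problem is due to Osadnik \cite{Osa23}. For uncapacitated $k$-median in polynomial time, recent preprints give the ratio $1.95$ \cite{Buh26} and announce $1+\frac2e+\epsilon$ \cite{OAI26}. For capacitated $k$-median, polynomial-time constant ratios are known when the capacities or the number of facilities may be exceeded by a factor of $1+\epsilon$; see \cite{DL26} and the references there.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains definitions and states two subroutines. Section~\ref{sec:alg} proves Theorems~\ref{thm:main} and~\ref{thm:list}. Section~\ref{sec:cover} gives the coverage subroutine, and Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. The remaining proofs are in the appendix.

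\section{Preliminaries}\label{sec:prelim}

We write $(a)^+=\max\{a,0\}$, and $\ball(p,r)=\{j\in C:d(p,j)\le r\}$. Note that a ball contains only clients. Throughout, $\epsilon\le\frac1{10}$ and $1/\epsilon$ is an integer. Polynomial factors in the bit length of the distances are suppressed.

\subsection{Norms}

A norm $f$ on $\R^n_{\ge0}$ is \emph{monotone} if $x\le y$ implies $f(x)\le f(y)$, and \emph{symmetric} if it is invariant under permuting coordinates. An \emph{ordered norm} has the form $\sum_\ell w_\ell x^\downarrow_\ell$, where $w_1\ge\dots\ge w_n\ge0$, $w_1>0$, and $x^\downarrow$ is $x$ sorted in non-increasing order. The sum of the $\ell$ largest coordinates is $\Top_\ell(x)$, interpolated linearly for fractional $\ell$. Every monotone symmetric norm is a maximum of ordered norms \cite{CS19}. Therefore
\begin{equation}\label{eq:major}
x\preceq y\quad\Longrightarrow\quad f(x)\le f(y).
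\end{equation}

For $t\ge0$ let $\Phi_t(x)=\sum_j(x_j-t)^+$ and $\Phi^q_t(x)=(1-q)\Phi_t(x)+q\,\Phi_t(3x)$. A non-increasing function $\varphi\ge0$ on $[0,n]$ satisfies $\int_0^\ell\varphi=\min_{t\ge0}\big(\ell t+\int_0^n(\varphi-t)^+\big)$. Applied to the step function that defines $T_q(x)$, this gives
\begin{equation}\label{eq:top}
\Top_\ell(T_q(x))=\min_{t\ge0}\big(\ell t+\Phi^q_t(x)\big)\qquad\text{for all }\ell\in[n].
\end{equation}
Since $T_0(x)=x^\downarrow$, the case $q=0$ is the usual formula for $\Top_\ell(x)$. Also, $T_q(\beta x)=\beta T_q(x)$ for $\beta\ge0$.

\begin{observation}\label{obs:T}
Let $x,y\in\R^n_{\ge0}$ and $q\in[0,1]$.
\begin{enumerate}
\item[(a)] If $\beta\ge1$ and $\Phi_t(x)\le\beta\,\Phi^q_t(y)$ for all $t\ge0$, then $x\preceq\beta\,T_q(y)$.
\item[(b)] If $x\preceq y$, then $T_q(x)\preceq T_q(y)$.
\item[(c)] If $0<q\le q'\le1$, then $T_{q'}(y)\preceq\frac{q'}{q}\,T_q(y)$.
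\end{enumerate}
\end{observation}

\begin{lemma}\label{lem:values}
Every monotone symmetric norm has $\alpha(f)\le3$. For $p<\infty$ we have $\alpha(L_p)\le(1+(3^p-1)/e)^{1/p}$, and for $c\in(0,1]$ we have $\alpha(\Top_{cn})\le\min\{3,1+\frac2{ec}\}$. Both bounds are attained in the limit $n\to\infty$. An ordered norm has $\alpha(f)=1+2\max_{m\in[n]}\omega(m/e)/\omega(m)$.
\end{lemma}

Both statements are proved in Appendix~\ref{app:missing}.

\subsection{Solutions and Guesses}

\begin{definition}
A \emph{feasible solution} is a set $S\subseteq F$ with $|S|\le k$ and an assignment $\sigma\in S^C$ with $|\sigma^{-1}(i)|\le u_i$ for all $i\in S$. Its \emph{distance vector} is $(d(j,\sigma_j))_{j\in C}$.
\end{definition}

To \emph{guess} a value means to branch over all possibilities, and we analyze the branch in which all guesses are correct. On other branches, a computation is abandoned if it fails or exceeds a bound proved for the correct branch. We measure guesses in bits.

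We use color coding \cite{AYZ95} in the deterministic form of Naor, Schulman and Srinivasan \cite{NSS95}. For a ground set of size at most $N$ and an integer $z$, one can construct $2^{O(z)}\log N$ maps into $[z]$, in time $2^{O(z)}\poly(N)$, such that every $z$-element subset is mapped injectively by one of them. Guessing that map costs $O(z+\log\log N)$ bits.

\subsection{Simultaneous Coverage}

The following theorem is proved in Section~\ref{sec:cover}. Here and later, a set of slots used as a subscript denotes a union or a sum, as in $J_A=\bigcup_{a\in A}J_a$ and $n_A=\sum_{a\in A}n_a$.

\begin{theorem}\label{thm:cover}
Suppose we are given:
\begin{itemize}
\item a partition of $C$ into at most $Q$ \emph{cells}, and a family $\calU$ of at most $Q$ unions of cells;
\item sets $F_1,\dots,F_k\subseteq F$, and a set $W$ of at most $K$ \emph{slots}, where $K\ge k$;
\item for each $a\in W$, a color $c(a)\in[k]$ and sets $D_a(i)\subseteq C$ for $i\in F_{c(a)}$.
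\end{itemize}
Let $i^*_c\in F_c$ be unknown facilities, and let $J_a\subseteq D_a(i^*_{c(a)})$ be unknown, non-empty, pairwise disjoint sets of sizes $n_a$. There is a procedure that runs in time $\poly(N,Q,2^K,1/\epsilon)$ and guesses $\poly(K/\epsilon)\cdot(\log Q+\log\log N)^2$ bits. With correct guesses, it returns facilities $i_c\in F_c$ with $u_{i_c}\ge u_{i^*_c}$ such that
\begin{equation}\label{eq:cover}
\Big|U\cap\bigcup_{a\in A}D_a(i_{c(a)})\Big|\ \ge\ \Big(1-\frac1e\Big)|U\cap J_A|-\epsilon\,n_A\qquad\text{for all }A\subseteq W,\ U\in\calU .
\end{equation}
\end{theorem}

\subsection{Finding an Assignment for Given Open Facilities}

For a fixed norm, \cite{DLP26} shows how to find a near-optimal assignment once the facilities are chosen. We need a version that does not depend on the norm. Appendix~\ref{app:assign} gives a short proof based on the same separation of scales.

\begin{theorem}\label{thm:assign}
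Given $S\subseteq F$ with $|S|\le k$, one can compute a list of feasible assignments to $S$ in time $2^{\poly(k/\epsilon)}\poly(N)$, with the following property. For every feasible assignment to $S$, with distance vector $y$, some assignment in the list has a distance vector $y'\preceq(1+O(\epsilon))\,y$.
\end{theorem}

\section{FPT Time $(\alpha(f)+\epsilon)$-Approximation for Minimum-Norm Capacitated $k$-Clustering}\label{sec:alg}

Fix a feasible target solution with distance vector $v$. By guessing how many of its facilities serve a client, we may assume that it has exactly $k$ non-empty clusters $(i^*_c,J^*_c)$, $c\in[k]$. Algorithm~\ref{alg:main} keeps a candidate set $F_c$ for each cluster. These sets only shrink, and with correct guesses $F_c$ always contains $i^*_c$.

\begin{algorithm}[h]
\caption{One branch of the algorithm for Theorem~\ref{thm:list}}\label{alg:main}
\begin{algorithmic}[1]
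\State guess a partition of $F$ into color classes $F_1,\dots,F_k$, and a set $\calR$ of radii
\State for each color $c$, guess a level $\lambda_c$ and a coarse pivot $p_c$
\State anchor slots at pivots while possible, and partition $C$ into cells
\State prune the sets $F_c$ to keep a surplus for the slots that remain loose
\State prune the sets $F_c$ to cover the small slots exactly
\State choose $i_c\in F_c$ for all $c\in[k]$ using Theorem~\ref{thm:cover}
\State \Return the assignments to $\{i_1,\dots,i_k\}$ given by Theorem~\ref{thm:assign}
\end{algorithmic}
\end{algorithm}

\subsection{Steps 1 and 2 of Algorithm~\ref{alg:main}: Guessing Colors, Levels and Coarse Pivots}

Guess a coloring of $F$ with $k$ colors under which the target facilities have distinct colors. Number the clusters so that $i^*_c$ has color $c$, and let $F_c$ be the class of color $c$. Guess $L=\max_jv_j$ and put
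\[
\calR=\big\{L(1+\epsilon)^{-s}: s=0,1,\dots,\lceil\log_{1+\epsilon}(n/\epsilon)\rceil\big\},\qquad R=|\calR| .
\]
(If $L=0$, then $\calR=\{0\}$.) Let $\bar v_j$ be the smallest element of $\calR$ that is at least $v_j$. Then $\bar v_j\le(1+\epsilon)v_j+\epsilon L/n$, and so $\bar v\preceq(1+2\epsilon)v$. We use the parameters
\[
K=\frac k{\epsilon^2},\qquad Q=2^K(R+1)^k,\qquad \eta=\frac{\epsilon}{kQ},\qquad \theta=\frac{\epsilon}{4kRK^2Q}.
\]
For $\rho\in\calR$ and $X\subseteq C$, let $n_{>\rho}=|\{j\in C:\bar v_j>\rho\}|$ and $X_{\le\rho}=\{j\in X:\bar v_j\le\rho\}$.

\begin{definition}
The \emph{level} $\lambda(X)$ of a non-empty set $X\subseteq C$ is the smallest $\rho\in\calR$ with $|X_{\le\rho}|>\eta\,n_{>\rho}$.
\end{definition}

The level exists because $\rho=L$ qualifies. The inequality holds for all $\rho\ge\lambda(X)$ in $\calR$, and $X\subseteq X'$ implies $\lambda(X)\ge\lambda(X')$. We guess $\lambda_c:=\lambda(J^*_c)$ for each $c$.

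\begin{lemma}\label{lem:coarse}
After guessing $O(\log\log N)$ further bits, we can compute a set of at most $k+2/\eta$ points, one of which is within distance $4\lambda_c$ of $i^*_c$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_c$, and guess the power of two $m$ with $m\le|(J^*_c)_{\le\lambda}|<2m$. Among the facilities $p$ with $|\ball(p,\lambda)|\ge m$, take a maximal set $P$ with pairwise distances greater than $4\lambda$. Since $i^*_c$ is such a facility, it is within $4\lambda$ of $P$.

The balls $\ball(p,\lambda)$, $p\in P$, are disjoint. Each set $(J^*_{c'})_{\le\lambda}$ has diameter at most $2\lambda$, so it meets at most one of them. Every other ball contains only clients with $\bar v_j>\lambda$, so there are at most $n_{>\lambda}/m<2/\eta$ other balls.
\end{proof}

We guess this point, call it $p_c$, and remove from $F_c$ all facilities at distance more than $4\lambda_c$ from $p_c$.

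\subsection{Step 3 of Algorithm~\ref{alg:main}: Anchoring Slots}

A \emph{slot} is a pair $a=(c,\rho)$ with $c\in[k]$, $\rho\in\calR$ and $\rho\ge\lambda_c$. It is \emph{near} if $\rho\le\lambda_c/\epsilon$, and \emph{far} otherwise. There are at most $kR$ slots. At most $K$ of them are near, because $(1+\epsilon)^{1/\epsilon^2}>1/\epsilon$. Put $\kappa=1+8\epsilon$, and define the \emph{backup radius} $r_a$ to be $3\kappa\rho$ for a near slot and $\kappa\rho$ for a far slot.

A slot $a=(c,\rho)$ is \emph{anchored} once we have fixed a set $E_a\subseteq C$ with
\begin{equation}\label{eq:anchor}
\ball(i^*_c,\rho)\ \subseteq\ E_a\ \subseteq\ \ball(i,r_a)\qquad\text{for all }i\in F_c .
\end{equation}
Otherwise it is \emph{loose}. Every far slot is anchored from the start by $E_a=\ball(p_c,\rho+4\lambda_c)$. This satisfies \eqref{eq:anchor} since $8\lambda_c\le8\epsilon\rho$.

To anchor a near slot, we need a point $p$ with $d(p,i^*_c)\le(1+2\epsilon)\rho$. Given $p$, we remove from $F_c$ the facilities at distance more than $(1+2\epsilon)\rho$ from $p$, and set $E_a=\ball(p,(2+2\epsilon)\rho)$. Then \eqref{eq:anchor} holds, as $3+4\epsilon\le3\kappa$.

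At any time, two clients are in the same \emph{cell} if they lie in exactly the same sets $E_a$. Let
\[
\calU=\{C\setminus E_B: B\text{ is a set of anchored slots}\}.
\]
The sets $E_a$ of the far slots of one color form a chain. So there are at most $Q$ cells, and $|\calU|\le Q$.

We apply the following rules to loose slots $a=(c,\rho)$ until neither applies. Each time, we guess whether a rule applies and to which slot. Each application anchors a near slot, so there are at most $K$ applications.
\begin{enumerate}
\item[(R1)] If $d(p_{c'},i^*_c)\le(1+2\epsilon)\rho$ for some color $c'$, guess $c'$ and anchor $a$ using $p_{c'}$.
\item[(R2)] Suppose that for some current cell $\tau$, the set $X=J^*_c\cap\tau$ is non-empty, $\lambda(X)\le\rho$, and
\[
|\ball(i^*_c,3\rho)\cap\tau|\le|X_{\le\rho}|/\theta .
\]
Then guess $\tau$, and anchor $a$ using a client guessed from the set in Lemma~\ref{lem:fine}.
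\end{enumerate}

\begin{lemma}\label{lem:fine}
In the situation of (R2), after guessing $O(\log\log N)$ further bits, we can compute a set of $O(k\log N/\theta)$ clients that meets $\ball(i^*_c,\rho)$.
\end{lemma}
\begin{proof}
Guess the power of two $m$ with $m\le|X_{\le\rho}|<2m$, and compute
\[
Y=\{j\in\tau:|\ball(j,2\rho)\cap\tau|\le2m/\theta\}.
\]
For $j\in X_{\le\rho}$ we have $\ball(j,2\rho)\subseteq\ball(i^*_c,3\rho)$, so $X_{\le\rho}\subseteq Y$. Hence $|\ball(i^*_c,\rho)\cap Y|\ge m$.

For each $c'$, the set $Y\cap(J^*_{c'})_{\le\rho}$ lies in $\tau$ and has diameter at most $2\rho$. By the definition of $Y$, it has at most $2m/\theta$ elements. Since $\lambda(X)\le\rho$, we also have $n_{>\rho}<2m/\eta\le2m/\theta$. Thus $|Y|\le2(k+1)m/\theta$.

Now greedily hit all those sets $\ball(i,\rho)\cap Y$, $i\in F$, that have at least $m$ elements. In each step, some client of $Y$ lies in an $m/|Y|$ fraction of the sets not yet hit. So at most $1+(|Y|/m)\ln N$ clients are chosen.
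\end{proof}

From now on, the anchors, the cells and $\calU$ are final. For the analysis, we raise some of the target distances. For a client $j\in J^*_c$ in cell $\tau$, let
\[
\hat v_j=\max\{\bar v_j,\ \lambda(J^*_c\cap\tau)\}\ \ge\ \lambda_c .
\]
For a slot $a=(c,\rho)$, let $J_a=\{j\in J^*_c:\hat v_j=\rho\}$ and $n_a=|J_a|$. The sets $J_a$ partition $C$. We have $J_a\subseteq\ball(i^*_c,\rho)$, and so $J_a\subseteq E_a$ if $a$ is anchored.

\begin{lemma}\label{lem:raise}
For each $\rho\in\calR$ we have $|\{j:\hat v_j>\rho\}|\le(1+\epsilon)n_{>\rho}$. Moreover, $\hat v\preceq(1+\epsilon)(1+2\epsilon)v$.
\end{lemma}
\begin{proof}
A client with $\bar v_j\le\rho<\hat v_j$ lies in $X_{\le\rho}$ for one of the at most $kQ$ sets $X=J^*_c\cap\tau$, and this set has $\lambda(X)>\rho$. Each such set satisfies $|X_{\le\rho}|\le\eta\,n_{>\rho}$. As $kQ\eta=\epsilon$, the first claim follows.

All coordinates of $\hat v$ and $\bar v$ lie in $\calR$, so the same comparison holds at every real threshold. Integrating over the thresholds above $t$ gives $\Phi_t(\hat v)\le(1+\epsilon)\Phi_t(\bar v)$. Observation~\ref{obs:T}(a) with $q=0$ gives $\hat v\preceq(1+\epsilon)\bar v$.
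\end{proof}

\subsection{Steps 4 and 5 of Algorithm~\ref{alg:main}: Pruning for Loose Slots and Small Slots}

The \emph{owner} of a cell $\tau$ is a slot $b$ that maximizes $|J_b\cap\tau|$, with ties broken in a fixed way. It satisfies $|J_b\cap\tau|\ge|\tau|/(kR)$.

\begin{lemma}\label{lem:loose}
Let $a=(c,\rho)$ be a loose slot, let $\tau$ be a cell that meets $J_a$, and let $b=(c',\rho')$ be the owner of $\tau$. Then:
\begin{enumerate}
\item[(a)] $|\ball(i^*_c,3\rho)\cap\tau|>|J_a\cap\tau|/\theta$;
\item[(b)] $b$ is anchored and $\tau\subseteq E_b$;
\item[(c)] $b$ is near, or $\epsilon\rho<\rho'\le\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X=J^*_c\cap\tau$. By the definition of $\hat v$, we have $\lambda(X)\le\rho$ and $J_a\cap\tau\subseteq X_{\le\rho}$. Since (R2) does not apply,
\begin{equation}\label{eq:sparse}
|\tau|\ \ge\ |\ball(i^*_c,3\rho)\cap\tau|\ >\ |X_{\le\rho}|/\theta .
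\end{equation}
This proves (a).

If $b$ were loose, then (a) applied to $b$ would give $|\tau|>|J_b\cap\tau|/\theta\ge|\tau|/(\theta kR)\ge|\tau|$. So $b$ is anchored. The set $E_b\supseteq J_b$ meets the cell $\tau$ and therefore contains it. This proves (b).

If $\rho'>\rho$, then Lemma~\ref{lem:raise}, the inequality $\lambda(X)\le\rho$ and \eqref{eq:sparse} give
\[
|J_b\cap\tau|\le2n_{>\rho}<\frac{2|X_{\le\rho}|}{\eta}<\frac{2\theta}{\eta}|\tau|\le\frac{|\tau|}{kR},
\]
which is impossible for an owner. If $b$ is far and $\rho'\le\epsilon\rho$, then $\tau\subseteq E_b\subseteq\ball(p_{c'},2\epsilon\rho)$. A client of $J_a\cap\tau$ then shows that $d(i^*_c,p_{c'})\le(1+2\epsilon)\rho$, so (R1) would apply to $a$. This proves (c).
\end{proof}

\paragraph{Loose slots.}
For each loose slot $a=(c,\rho)$, at most $2K$ slots $b$ satisfy Lemma~\ref{lem:loose}(c). For each of them, we guess whether $b$ owns a cell that meets $J_a$. If so, we guess such a cell $\tau_{a,b}$ for which $|J_a\cap\tau_{a,b}|$ is largest. We also guess the largest power of two $m$ that is at most $|\ball(i^*_c,3\rho)\cap\tau_{a,b}|$. We keep in $F_c$ only the facilities $i$ with $|\ball(i,3\rho)\cap\tau_{a,b}|\ge m$. By Lemma~\ref{lem:loose}(a),
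\begin{equation}\label{eq:surplus}
|\ball(i,3\rho)\cap\tau_{a,b}|\ \ge\ \frac{|J_a\cap\tau_{a,b}|}{2\theta}\qquad\text{for all }i\in F_c .
\end{equation}

\paragraph{Small slots.}
A near slot is \emph{small} if $n_a<K/\epsilon$. We cover these slots without any loss, using color coding as in \cite{Bla03}. Let $Z$ be the union of the sets $J_a$ over the small slots, so $|Z|\le K^2/\epsilon$. We guess $|Z|$ and, if $Z\ne\emptyset$, a labeling $C\to[|Z|]$ that is injective on $Z$. For each label, we guess the slot $(c,\rho)$ and the cell of the member of $Z$ with that label. We keep in $F_c$ only the facilities $i$ for which $\ball(i,\rho)$ contains a client with that label in that cell.

\subsection{Steps 6 and 7 of Algorithm~\ref{alg:main}: Choosing the Facilities}

We guess the set $W$ of near slots with $n_a>0$. We apply Theorem~\ref{thm:cover} with $D_a(i)=\ball(i,\rho)$ for $a=(c,\rho)\in W$. It returns facilities $i_c\in F_c$ with $u_{i_c}\ge u_{i^*_c}\ge|J^*_c|$. They are distinct because their colors differ. Step 7 applies Theorem~\ref{thm:assign} to them.

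For a slot $a=(c,\rho)$, write $D_a=\ball(i_c,\rho)$ and $\hat E_a=\ball(i_c,r_a)$. By \eqref{eq:anchor}, $E_a\subseteq\hat E_a$ when $a$ is anchored. If $A\subseteq W$ contains only small slots, then Step 5 gives each $j\in J_A$ a client of $D_A$ with the same label and the same cell. This map is injective, and every $U\in\calU$ is a union of cells. Hence
\begin{equation}\label{eq:small}
|U\cap D_A|\ \ge\ |U\cap J_A|\qquad\text{for all }U\in\calU .
\end{equation}

\subsection{Analysis of Cost}

Let $q=\frac1e+3\epsilon$. Each slot $a$ receives $n_a$ seats. If $a$ is near, then $x_a=\lceil(1-q)n_a\rceil$ of them are \emph{direct} seats, adjacent to the clients in $D_a$. All other seats, including all seats of far slots, are \emph{backup} seats, adjacent to the clients in $\hat E_a$. There are $n$ seats in total.

\begin{lemma}\label{lem:hall}
There is a perfect matching between the seats and the clients.
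\end{lemma}
\begin{proof}
Consider any set of seats. Let $B$ be the set of slots that have a backup seat in it, and let $A\subseteq W$ be the set of the other slots that have a seat in it. The set has at most $x_A+n_B$ seats, and its neighborhood contains $D_A\cup\hat E_B$. By Hall's theorem, it suffices to prove
\begin{equation}\label{eq:hall}
|D_A\cup\hat E_B|\ \ge\ x_A+n_B .
\end{equation}
Split $B$ into its anchored slots $B_1$ and its loose slots $B_2$. Let $U=C\setminus E_{B_1}\in\calU$ and $s=|U\cap J_{B_2}|$. The set $E_{B_1}$ contains the disjoint sets $J_{B_1}$, $J_{B_2}\setminus U$ and $J_A\setminus U$. The first two have $n_B-s$ elements together. Therefore
\begin{equation}\label{eq:base}
|D_A\cup\hat E_B|\ \ge\ |E_{B_1}|+|U\cap D_A|\ \ge\ n_B-s+|J_A\setminus U|+|U\cap D_A| .
\end{equation}

\emph{Case 1: $n_A\ge K/\epsilon$ and $s\le\epsilon n_A$.} By \eqref{eq:cover}, the right side of \eqref{eq:base} is at least $n_B+(1-\frac1e-2\epsilon)n_A$. Since $x_A\le(1-q)n_A+K\le(1-\frac1e-2\epsilon)n_A$, we obtain \eqref{eq:hall}.

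\emph{Case 2: $n_A<K/\epsilon$ and $s=0$.} All slots of $A$ are small. By \eqref{eq:small}, the right side of \eqref{eq:base} is at least $n_B+n_A$.

\emph{Case 3: neither case applies.} Then $s\ge1$ and $n_A\le Ks/\epsilon$. There are a slot $a\in B_2$ and a cell $\tau\subseteq U$ with $|J_a\cap\tau|\ge s/(KQ)$. Let $b$ be the owner of $\tau$. By Lemma~\ref{lem:loose}(b), $b$ is anchored and $\tau\subseteq E_b$. The first fact gives $b\notin B_2$. The second gives $b\notin B_1$, because $\tau\subseteq U$. So $b\notin B$.

Let $\tau'=\tau_{a,b}$ and $w=|J_a\cap\tau'|$. By the choice of $\tau_{a,b}$, we have $w\ge s/(KQ)$. The cell $\tau'$ lies either in $U$ or in $E_{B_1}$.
\begin{itemize}
\item If $\tau'\subseteq U$, then by \eqref{eq:surplus} the set $\hat E_a$ has at least $w/(2\theta)$ clients outside $E_{B_1}$.
\item If $\tau'\subseteq E_{B_1}$, then $E_{B_1}$ contains $J_b\cap\tau'$, which is disjoint from $J_B$. Since $b$ owns $\tau'$, Lemma~\ref{lem:loose}(a) gives $|J_b\cap\tau'|\ge|\tau'|/(kR)\ge w/(\theta kR)$.
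\end{itemize}
Either way, $\hat E_B$ has at least $w/(2\theta kR)$ clients besides the $n_B-s$ clients of $J_{B_1}\cup(J_{B_2}\setminus U)$. So
\[
|\hat E_B|\ \ge\ n_B-s+\frac{s}{2\theta kRKQ}\ =\ n_B-s+\frac{2Ks}{\epsilon}\ \ge\ n_B+n_A . \qedhere
\]
\end{proof}

Assign each client matched to a seat of slot $(c,\rho)$ to the facility $i_c$. Then $i_c$ serves exactly $|J^*_c|\le u_{i_c}$ clients, so the assignment is feasible. Let $y$ be its distance vector.

In a slot $a=(c,\rho)$, all $n_a$ seats are filled at distance at most $3\kappa\rho$, and at least $(1-q)n_a$ of them at distance at most $\kappa\rho$. Hence $\Phi_t(y)\le\Phi^q_t(\kappa\hat v)$ for all $t\ge0$. By Observation~\ref{obs:T} and Lemma~\ref{lem:raise},
\[
y\ \preceq\ \kappa\,T_q(\hat v)\ \preceq\ \kappa(1+3e\epsilon)\,T(\hat v)\ \preceq\ (1+O(\epsilon))\,T(v).
\]
Step 7 loses another factor of $1+O(\epsilon)$. After rescaling $\epsilon$, we have the guarantee of Theorem~\ref{thm:list}.

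For Theorem~\ref{thm:main}, we return the solution in the list with the smallest $f$-cost. Take $v$ to be the distance vector of an optimum solution. By \eqref{eq:major}, our cost is at most $(1+\epsilon)f(T(v))\le(\alpha(f)+3\epsilon)f(v)$, and we rescale $\epsilon$ once more.

\subsection{Analysis of Runtime}

There are at most $N^2$ choices for $L$. Since $R=O(\epsilon^{-1}\log(n/\epsilon))$, each of $\log R$, $\log Q$, $\log(1/\eta)$ and $\log(1/\theta)$ is at most $\poly(k/\epsilon)\cdot\log\log N$. Apart from $L$, Steps 1--5 make $\poly(k/\epsilon)$ guesses, each of $\poly(k/\epsilon)\cdot\log\log N$ bits. Together with Step 6, we guess at most $P\cdot(\log\log N)^2$ bits, for some $P=\poly(k/\epsilon)$. We have
\begin{equation}\label{eq:bits}
2^{P(\log\log N)^2}\ \le\ 2^{P^2}\cdot2^{(\log\log N)^4}\ =\ 2^{P^2}\cdot O(N).
\end{equation}
The same bound applies to $Q$. So both the number of branches and the time per branch are $2^{\poly(k/\epsilon)}\poly(N)$.

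\section{Simultaneous Coverage with Few Guesses}\label{sec:cover}

This section proves Theorem~\ref{thm:cover}. Let $\gamma=\epsilon/(20k)$. For $x\in\R^C$ and $X\subseteq C$, we write $x(X)=\sum_{j\in X}x(j)$, and $\one_X$ is the indicator vector of $X$.

\subsection{The Fractional Model}

For each $a\in W$, guess an integer $m_a$ with $n_a\le m_a\le(1+\gamma)n_a$. It can be taken of the form $\lfloor(1+\gamma)^s\rfloor$.

Let $M=\lceil\ln(4Q)/(2\gamma^2)\rceil$, and consider $M$ independent uniform samples from $J_a$. Let $\pi_{a,U}$ be the fraction of the samples that lie in $U$. By Hoeffding's inequality, $\pi_{a,U}$ differs from $|J_a\cap U|/n_a$ by more than $\gamma$ with probability at most $1/(2Q)$. So some outcome has error at most $\gamma$ for all $U\in\calU$. We guess only the \emph{cells} of the $M$ clients in that outcome. This determines all the numbers $\pi_{a,U}$, and $\big|m_a\pi_{a,U}-|J_a\cap U|\big|\le2\gamma m_a$.

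Let $\calG$ be the polytope of all $g=(g_a)_{a\in W}$, with $g_a\in\R^C_{\ge0}$, that satisfy
\[
\sum_{a\in W}g_a(j)\le1\quad\forall j,\qquad g_a(C)\le m_a\quad\forall a,\qquad |g_a(U)-m_a\pi_{a,U}|\le2\gamma m_a\quad\forall a,U .
\]
It contains $g^*=(\one_{J_a})_{a\in W}$. Every $g\in\calG$ therefore satisfies
\begin{equation}\label{eq:stat}
|g_a(U)-g^*_a(U)|\le4\gamma m_a\qquad\text{for all }a\in W,\ U\in\calU .
\end{equation}
Our potential is $\Psi(g)=\sum_a\|g_a\|_2^2/m_a$, which lies in $[0,K]$ on $\calG$.

\subsection{Choosing Facilities or Adding a Cut}

For $A\subseteq W$ and $c\in[k]$, let $g_{c,A}$ be the sum of the $g_a$, and let $D_{c,A}(i)$ be the union of the $D_a(i)$, both over the slots $a\in A$ of color $c$. Suppose that $g$ and $i_1,\dots,i_{c-1}$ are fixed. For $A\subseteq W$ and $U\in\calU$, define $h_{c,A,U}\in[0,1]^C$ by the coordinatewise product
\[
h_{c,A,U}=\one_U\cdot\prod_{c'<c}\big(1-\one_{D_{c',A}(i_{c'})}\big)\cdot\prod_{c'>c}\big(1-g_{c',A}\big).
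\]
The pair $(A,U)$ is \emph{active at $c$} if $\big|U\cap\bigcup_{c'<c}D_{c',A}(i_{c'})\big|<m_A$. A facility $i\in F_c$ \emph{passes} if every pair that is active at $c$ satisfies
\begin{equation}\label{eq:test}
\ip{\one_{D_{c,A}(i)}}{h_{c,A,U}}\ \ge\ \ip{g_{c,A}}{h_{c,A,U}}-6\gamma m_A .
\end{equation}

\begin{algorithm}[h]
\caption{Simultaneous coverage}\label{alg:cover}
\begin{algorithmic}[1]
\State $g\gets$ the minimizer of $\Psi$ over $\calG$
\For{$c=1,\dots,k$}
\State guess whether $i^*_c$ passes
\State if it does, let $i_c$ be a passing facility in $F_c$ of largest capacity
\State otherwise, guess an active pair for which $i^*_c$ violates \eqref{eq:test}, add the cut of Lemma~\ref{lem:cut} to $\calG$, and go to Step 1
\EndFor
\State \Return $i_1,\dots,i_k$
\end{algorithmic}
\end{algorithm}

With correct guesses, Step 4 of Algorithm~\ref{alg:cover} ensures that $u_{i_c}\ge u_{i^*_c}$.

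\begin{lemma}\label{lem:cut}
Given an active pair $(A,U)$ for which $i^*_c$ violates \eqref{eq:test}, we can compute a linear inequality that $g^*$ satisfies. Adding it to $\calG$ increases $\min_{\calG}\Psi$ by at least $\gamma^2/2$.
\end{lemma}
\begin{proof}
Write $h=h_{c,A,U}$ and $h'=\one_U-h\in[0,1]^C$. We use $1-\prod(1-z_l)\le\sum z_l$ for $z_l\in[0,1]$. As the pair is active,
\[
h'(C)\le\Big|U\cap\bigcup_{c'<c}D_{c',A}(i_{c'})\Big|+\sum_{c'>c}g_{c',A}(C)\le2m_A .
\]
We have $g^*_{c,A}\le\one_{D_{c,A}(i^*_c)}$ and $h\ge0$. So the violation of \eqref{eq:test} implies $\ip{g^*_{c,A}-g_{c,A}}{h}<-6\gamma m_A$. By \eqref{eq:stat}, $\ip{g^*_{c,A}-g_{c,A}}{\one_U}\ge-4\gamma m_A$. Subtracting gives $\ip{g^*_{c,A}-g_{c,A}}{h'}>2\gamma m_A$.

Round the coordinates of $h'$ down to multiples of $\gamma$, and call the result $\tilde h$. Since $g^*_{c,A}(C)\le m_A$ and $g\ge0$, we get $\ip{g^*_{c,A}-g_{c,A}}{\tilde h}>\gamma m_A$. Let $\xi$ be the number $\ip{g_{c,A}}{\tilde h}+\gamma m_A$, rounded up to a multiple of $\gamma$. The cut, in variables $g'$, is
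\[
\ip{g'_{c,A}}{\tilde h}\ \ge\ \xi .
\]
The point $g^*$ satisfies it, because $\ip{g^*_{c,A}}{\tilde h}$ is a multiple of $\gamma$.

Let $g'$ be the new minimizer. We have $\|\tilde h\|_2^2\le h'(C)\le2m_A$. Two applications of the Cauchy--Schwarz inequality give
\[
(\gamma m_A)^2\le\ip{g'_{c,A}-g_{c,A}}{\tilde h}^2\le2m_A\,\|g'_{c,A}-g_{c,A}\|_2^2\le2m_A^2\,\Psi(g'-g).
\]
An active pair has $m_A>0$, so $\Psi(g'-g)\ge\gamma^2/2$. Finally, $g$ minimizes the squared Euclidean norm $\Psi$ over a convex set that contains $g'$. Hence $\Psi(g')\ge\Psi(g)+\Psi(g'-g)$.
\end{proof}

\begin{lemma}
The facilities returned by Algorithm~\ref{alg:cover} satisfy \eqref{eq:cover}.
\end{lemma}
\begin{proof}
Fix $(A,U)$ and consider the last round. If the pair is not active at some $c$, then the left side of \eqref{eq:cover} is at least $m_A\ge n_A$, and we are done. Otherwise, for $0\le c\le k$, let
\[
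H_c=\sum_{j\in U}\Big(1-\prod_{c'\le c}\big(1-\one_{D_{c',A}(i_{c'})}(j)\big)\prod_{c'>c}\big(1-g_{c',A}(j)\big)\Big).
\]
Then $H_k$ is the left side of \eqref{eq:cover}. Since $i_c$ passes,
\[
H_c-H_{c-1}=\ip{\one_{D_{c,A}(i_c)}-g_{c,A}}{h_{c,A,U}}\ge-6\gamma m_A .
\]
If $z_c\ge0$ and $z=\sum_cz_c\le1$, then $1-\prod_c(1-z_c)\ge1-e^{-z}\ge(1-\frac1e)z$. With \eqref{eq:stat}, this gives
\[
H_0\ \ge\ \Big(1-\frac1e\Big)\sum_{a\in A}g_a(U)\ \ge\ \Big(1-\frac1e\Big)|U\cap J_A|-4\gamma m_A .
\]
The total error is at most $(6k+4)\gamma m_A\le20k\gamma\,n_A=\epsilon\,n_A$.
\end{proof}

\subsection{Wrapping Up}

The polytope always contains $g^*$, so Lemma~\ref{lem:cut} shows that at most $2K/\gamma^2$ cuts are added. Each round guesses $O(K+\log Q)$ bits. The initial guesses take $O\big(K(M\log Q+\log\log N+\log\frac1\gamma)\big)$ bits. This is within the bound of Theorem~\ref{thm:cover}.

The coefficients of every cut are multiples of $\gamma$, so their bit length does not grow from round to round. Each minimizer is the solution of a convex quadratic program and can be computed exactly in polynomial time \cite{KTK80}. Testing a facility involves at most $2^KQ$ pairs. This completes the proof of Theorem~\ref{thm:cover}.

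\section{Gap-ETH Hardness for Replication-Invariant Norms}\label{sec:hard}

We prove Theorem~\ref{thm:hard} by a reduction from the following result.

\begin{theorem}[\cite{CGKLL19,Man20}]\label{thm:maxcov}
Assume (randomized) Gap-ETH and fix $\delta>0$. No FPT algorithm with parameter $k$ solves the following problem: given a set system whose universe $V$ can be covered by $k$ of its sets, find $k$ sets that cover at least $(1-\frac1e+\delta)|V|$ elements.
\end{theorem}

We use several scaled copies of the construction of Guha and Khuller \cite{GK99}. The capacities force each copy to use about $k$ facilities.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Suppose that an FPT $\alpha'$-approximation exists; note that $\alpha'<3$. Fix $n_0$ and $v\in\R^{n_0}_{\ge0}$ with $f(T(v))>\alpha'f(v)$, where $f=f_{n_0}$. By continuity, we may take $v$ positive and rational. By Observation~\ref{obs:T}(c), there is $q<\frac1e$ with $f(T_q(v))>\alpha'f(v)$. Choose a rational $\beta\in(0,1)$ so small that
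\[
\frac{(1-q)(1-\beta)}{1+2\beta n_0}>1-\frac1e .
\]
Consider an instance of the problem in Theorem~\ref{thm:maxcov}.

\emph{Removing large sets.} While some set has more than $(1+\beta)|V|/k$ uncovered elements, take it. Suppose that $t$ sets are taken and that they cover $x|V|$ elements. Then $t/k\le x/(1+\beta)$. If $x\ge\beta$, add $k-t$ sets greedily. Each covers at least a $1/k$ fraction of what remains, so the uncovered fraction is at most
\[
(1-x)(1-1/k)^{k-t}\le e^{-1-x+t/k}\le e^{-1-\beta^2/2}.
\]
This is below $\frac1e$ by a constant, and we are done. Otherwise, let $V'$ be the set of uncovered elements and $m=|V'|>(1-\beta)|V|$. Every set has at most $u=\lfloor(1+\beta)|V|/k\rfloor$ elements in $V'$.

\emph{The clustering instance.} For each $h\in[n_0]$, create an island with a client for each element of $V'$ and a facility of capacity $u$ for each set. In island $h$, a client is at distance $v_h$ from the sets that contain it and at distance $3v_h$ from the other sets. Two clients, or two facilities, of island $h$ are at distance $2v_h$. Points of different islands are at distance $\Delta=3n\max_hv_h$, where $n=n_0m$. This is a metric. We allow $n_0k$ open facilities.

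Opening a cover in each island is feasible and costs $f_n(v^{(m)})=f(v)$. So the algorithm returns a distance vector $y$ with $f_n(y)\le\alpha'f(v)$.

\emph{Recovering a good cover.} If a client were assigned to another island, then $3v^{(m)}\le(\Delta/n,\dots,\Delta/n)\preceq y$, and $f_n(y)\ge3f(v)$. So this does not happen. Each island therefore has at least $m/u\ge(1-2\beta)k$ open facilities, and hence at most $(1+2\beta n_0)k$.

Suppose that in every island $h$, at least $qm$ clients are served at distance $3v_h$. Then $\Phi_t(y)\ge m\,\Phi^q_t(v)$ for all $t\ge0$. By \eqref{eq:top}, $\Top_{m\ell}(y)\ge m\,\Top_\ell(T_q(v))$ for all $\ell\in[n_0]$. As functions of $s$, $\Top_s(y)$ is concave and $\Top_s(T_q(v)^{(m)})$ is linear between consecutive multiples of $m$. So $T_q(v)^{(m)}\preceq y$, which gives $f_n(y)\ge f(T_q(v))>\alpha'f(v)$, a contradiction.

Thus the open sets of some island cover more than $(1-q)m$ elements. If there are more than $k$ of them, then by averaging, some $k$ of them cover at least a $1/(1+2\beta n_0)$ fraction of their union. We find these by enumeration in FPT time. By the choice of $\beta$, they cover at least $(1-\frac1e+\delta)|V|$ elements for a constant $\delta>0$. This contradicts Theorem~\ref{thm:maxcov}.
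\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABM19} M.~Adamczyk, J.~Byrka, J.~Marcinkowski, S.~M. Meesum, M.~W{\l}odarczyk. Constant-factor FPT approximation for capacitated $k$-median. ESA 2019.
\bibitem{AYZ95} N.~Alon, R.~Yuster, U.~Zwick. Color-coding. \emph{J. ACM} 42(4), 1995.
\bibitem{An15} H.-C. An, A.~Bhaskara, C.~Chekuri, S.~Gupta, V.~Madan, O.~Svensson. Centrality of trees for capacitated $k$-center. \emph{Math. Program.} 154, 2015.
\bibitem{Bla03} M.~Bl\"aser. Computing small partial coverings. \emph{Inf. Process. Lett.} 85(6), 2003.
\bibitem{Buh26} R.-D. Buhai et al. A better-than-2 approximation for $k$-median, Parts I and II. arXiv:2610.18144 and arXiv:2610.17172, 2026.
\bibitem{CFLP00} R.~Carr, L.~Fleischer, V.~Leung, C.~Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
\bibitem{CS19} D.~Chakrabarty, C.~Swamy. Approximation algorithms for minimum norm and ordered optimization problems. STOC 2019.
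\bibitem{CVZ10} C.~Chekuri, J.~Vondr\'ak, R.~Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
\bibitem{CMD26} K.~Cheng, G.~Mo, H.~Ding. Constant-factor approximation for capacitated clustering in low dimension with $(1+\epsilon)k$ centers. arXiv:2610.40625, 2026.
\bibitem{CGKLL19} V.~Cohen-Addad, A.~Gupta, A.~Kumar, E.~Lee, J.~Li. Tight FPT approximations for $k$-median and $k$-means. ICALP 2019.
\bibitem{CL19} V.~Cohen-Addad, J.~Li. On the fixed-parameter tractability of capacitated clustering. ICALP 2019.
\bibitem{DL26} H.~Dai, S.~Li. Simpler algorithms for capacitated $k$-median with $(1+\epsilon)$-violations using new inequalities. arXiv:2610.23348, 2026.
\bibitem{DLP26} H.~Dai, S.~Li, S.~Peng. On tight FPT time approximation algorithms for $k$-clustering problems. ICALP 2026; arXiv:2512.04614.
\bibitem{FK99} A.~Frieze, R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19(2), 1999.
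\bibitem{GJ23} D.~Goyal, R.~Jaiswal. Tight FPT approximation for constrained $k$-center and $k$-supplier. \emph{Theor. Comput. Sci.} 940, 2023.
\bibitem{GK99} S.~Guha, S.~Khuller. Greedy strikes back: improved facility location algorithms. \emph{J. Algorithms} 31(1), 1999.
\bibitem{KTK80} M.~K. Kozlov, S.~P. Tarasov, L.~G. Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Comput. Math. Math. Phys.} 20(5), 1980.
\bibitem{Man20} P.~Manurangsi. Tight running time lower bounds for strong inapproximability of maximum $k$-coverage, unique set cover and related problems (via $t$-wise agreement testing theorem). SODA 2020; arXiv:1910.11850, Corollary 2.
\bibitem{NSS95} M.~Naor, L.~Schulman, A.~Srinivasan. Splitters and near-optimal derandomization. FOCS 1995.
\bibitem{OAI26} OpenAI. The approximation threshold for metric $k$-median. Preprint, September 2026.
\bibitem{Osa23} M.~Osadnik. Fixed parameter tractable algorithm and coreset for the ordered $k$-median problem. Master's thesis, Aalto University, 2023.
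\bibitem{TTV09} L.~Trevisan, M.~Tulsiani, S.~Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:assign}}\label{app:assign}

Let $\mathcal D$ be the set of positive distances between facilities of $S$. For each $\delta\in\mathcal D$, call the numbers $\epsilon\delta(1+\epsilon)^s$, $s=0,1,\dots$, \emph{critical}, up to the first one that is at least $2\delta/\epsilon$. There are $\poly(k/\epsilon)$ critical numbers.

For a client $j$, let $i_j$ be a nearest facility in $S$, and let $b_j=d(j,i_j)$. Call $j$ \emph{settled} if $\mathcal D$ has no element in $[\epsilon b_j,b_j/\epsilon]$. Call a pair $(j,i)\in C\times S$ \emph{free} if $j$ is settled and $d(i,i_j)\le\epsilon b_j$. A free pair has $d(j,i)\le(1+\epsilon)b_j$. A pair $(j,i)$ that is not free has two properties.
\begin{itemize}
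\item[(i)] \emph{We have $d(j,i)\in[\epsilon\delta,2\delta/\epsilon]$ for some $\delta\in\mathcal D$.} If $d(i,i_j)>\epsilon b_j$, take $\delta=d(i,i_j)$; then $\delta/2\le d(j,i)\le\delta+b_j\le2\delta/\epsilon$. Otherwise $j$ is not settled, so $b_j\in[\epsilon\delta,\delta/\epsilon]$ for some $\delta\in\mathcal D$, and $b_j\le d(j,i)\le2b_j$.
\item[(ii)] \emph{If $j$ is settled, then $b_j\le2\epsilon\,d(j,i)$.} Indeed, $d(i,i_j)>\epsilon b_j$ then forces $d(i,i_j)>b_j/\epsilon$, and $d(j,i)\ge d(i,i_j)/2$.
\end{itemize}

Fix a feasible assignment with distance vector $y$, and let $X$ be the set of clients that it assigns by pairs that are not free. For $j\in X$, round $y_j$ up to the next critical number. By (i), the result is at most $z_j:=(1+\epsilon)y_j$. For each $i\in S$ and each critical $\rho$, consider the number of clients of $X$ that are assigned to $i$ at rounded distance $\rho$. Guess an integer $m_{i,\rho}$ between this number and $1+\epsilon$ times this number. By \eqref{eq:bits}, there are $2^{\poly(k/\epsilon)}\poly(N)$ branches.

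Build a flow network in which each client supplies one unit and each $i\in S$ absorbs at most $u_i$ units. Client $j$ has an arc to $i$ if $(j,i)$ is free. It has an arc to a node $(i,\rho)$ if $d(j,i)\le\rho$, and this node has an arc of capacity $m_{i,\rho}$ to $i$. The fixed assignment shows that all supply can be routed. Compute an integral flow that does so, and let $y'$ be the distance vector of the resulting assignment. For every $t\ge0$,
\[
\Phi_t(y')\ \le\ \sum_{j\text{ settled}}\big((1+\epsilon)b_j-t\big)^+\ +\ (1+\epsilon)\sum_{j\in X}(z_j-t)^+ ,
\]
where we put $z_j=(1+\epsilon)y_j$ for all $j\in C$. In the first sum, a client $j\notin X$ contributes at most $(z_j-t)^+$. By (ii), a client $j\in X$ contributes at most $(2\epsilon z_j-t)^+\le2\epsilon(z_j-t)^+$. So $\Phi_t(y')\le(1+3\epsilon)\Phi_t(z)$. Observation~\ref{obs:T}(a) with $q=0$ gives $y'\preceq(1+3\epsilon)(1+\epsilon)y$. \qed

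\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:missing}

\begin{proof}[Proof of Observation~\ref{obs:T}]
For (a), we have $\Top_\ell(x)\le\ell t+\Phi_t(x)\le\beta(\ell t+\Phi^q_t(y))$. Minimize over $t$ and use \eqref{eq:top}.

For (b), note that $\Phi_t(x)=\max_{0\le\ell\le n}(\Top_\ell(x)-\ell t)$. So $x\preceq y$ implies $\Phi_t(x)\le\Phi_t(y)$ and $\Phi_t(3x)\le\Phi_t(3y)$. Now use \eqref{eq:top}.

Part (c) follows from \eqref{eq:top} and $\Phi^{q'}_t(y)\le\frac{q'}q\Phi^q_t(y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:values}]
Since $\Phi^q_t(v)\le\Phi_t(3v)$, we have $T(v)\preceq3v$, and so $\alpha(f)\le3$. Applying Jensen's inequality on each interval $[\ell-1,\ell]$ gives $\|T(v)\|_p^p\le(1-\frac1e+\frac{3^p}e)\|v\|_p^p$.

Let $f$ be an ordered norm. The inequality $\Phi^q_{t+t'}(x+y)\le\Phi^q_t(x)+\Phi^q_{t'}(y)$ and \eqref{eq:top} give $T(x+y)\preceq T(x)+T(y)$, because $T(x)$ and $T(y)$ are both sorted. So $f\circ T$ is subadditive. A sorted vector $v$ is a non-negative combination of the vectors $\one_{[m]}$, $m\in[n]$, and $f$ is linear on such combinations. Hence the supremum defining $\alpha(f)$ is attained at some $\one_{[m]}$. The formula follows from $f(\one_{[m]})=\omega(m)$ and $f(T(\one_{[m]}))=\omega(m)+2\omega(m/e)$.

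For $\Top_{cn}$, we have $\omega(s)\le\min\{s,cn\}$, with equality at integers. So $\omega(m/e)/\omega(m)\le\min\{1,\frac1{ec}\}$.

Finally, for the all-ones vector $v$, the vector $T(v)$ has $\lfloor n/e\rfloor$ coordinates equal to $3$, and all but one of its other coordinates equal $1$. This attains the bounds for $L_p$ and $\Top_{cn}$ as $n\to\infty$.
\end{proof}

\end{document}
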